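\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cO}{\mathcal O}

\title{The regularity of geodesics in generic sub-Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for an open dense set of distributions and for every metric, all sub-Riemannian length minimizers are $C^1$.
More precisely, they are $C^{1,1/3}$ and have contact of order at least $3/2$ with each of their tangent lines.
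The order $3/2$ is optimal: minimizers that are exactly $C^{1,1/2}$ exist for a nonempty open set of rank-two distributions in every dimension $n\ge4$, and for an open dense set when $n\ge14$.
Without genericity, we prove $C^1$ regularity for all smooth distributions of corank one.
In dimension three the exponent does not depend on the step, and for analytic distributions the optimal regularity is $C^{1,1/2}$.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

In this article a sub-Riemannian structure on a manifold $M$ is a smooth bracket-generating distribution $\Delta$ of constant rank with a smooth metric.
Length minimizers are defined on compact intervals, and their regularity is measured in arclength.
How regular they must be is one of the main questions of the subject~\cite[Problem~II]{Agrachev}.
The first non-smooth minimizer was found by Chitour, Jean, Monti, Rifford, Sacchelli, Sigalotti and Socionovo~\cite{CJMRSSS}, and the first interior singularity by Rossi, Schiavoni Piazza and Socionovo~\cite{RSS}.
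Cavallucci, Le Donne and Nicolussi Golo~\cite{CLN} then found a minimizer that is exactly $C^{1,1/2}$, and announced examples with arbitrarily small H\"older exponent.
These examples live in specially designed polynomial structures.
On the positive side, corners are excluded~\cite{HL}, and $C^1$ regularity is known in rank two up to step four~\cite{BCJPS} and for analytic distributions in dimension three~\cite{BDFPR}.

We determine what happens for a typical distribution.
In rank at least three, Chitour, Jean and Tr\'elat~\cite{CJT} showed that generically all minimizers are normal, hence smooth.
In rank two, strictly abnormal minimizers survive perturbation~\cite{LS}, and the results above decide neither $C^1$ regularity nor smoothness.
We show that the first holds generically and the second does not.
Spaces of distributions carry the Whitney $C^\infty$ topology, and $\Delta^j$ is the span of the brackets of length at most $j$.

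\begin{introtheorem}\label{thm:A}
Let $2\le k<\dim M$.
There is an open dense set of rank-$k$ distributions on $M$ for which, whatever the metric, every length minimizer $\gamma$ is of class $C^{1,1/3}$.
Moreover, at every time $t_0$, in local coordinates,
\begin{equation}\label{eq:contact}
 \gamma(t)=\gamma(t_0)+(t-t_0)\dot\gamma(t_0)+O\bigl(|t-t_0|^{3/2}\bigr)\qquad\text{as }t\to t_0.
\end{equation}
\end{introtheorem}

We say that a minimizer is \emph{exactly $C^{1,1/2}$} at $\gamma(t_0)$ if it is $C^{1,1/2}$ and the remainder in~\eqref{eq:contact} is bounded below by a positive multiple of $|t-t_0|^{3/2}$ near $t_0$.
Such a curve is not $C^{1,\alpha}$ for any $\alpha>1/2$.

\begin{introtheorem}\label{thm:B}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item Let $\Delta$ have rank two, and let $q$ be a point at which $\dim\Delta^5_q$ has its largest possible value, $14$.
Then, for every metric, $q$ is an interior point of a minimizer that is exactly $C^{1,1/2}$ at $q$.
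If $\dim M\ge14$, the rank-two distributions having such a point $q$ form an open dense set.
\item If $\dim M\ge4$ and $M$ carries a plane field, there is a nonempty open set of rank-two distributions on $M$ that have, for every metric, a minimizer that is exactly $C^{1,1/2}$ at an endpoint.
\end{enumerate}
\end{introtheorem}

Thus the singularity found in~\cite{CLN} is present in a generic rank-two structure of high dimension, and in the sense of~\eqref{eq:contact} a generic structure has no worse one.
In corank one, no genericity is needed.

\begin{introtheorem}\label{thm:C}
Let $\gamma$ be a length minimizer for a distribution $\Delta$ of corank one.
\begin{enumerate}[label=(\roman*)]
\item If the step is at most $s$ along $\gamma$, then $\gamma$ is $C^{1,1/(2s)}$.
\item If $\dim M=3$, then $\gamma$ is $C^{1,1/3}$ and satisfies~\eqref{eq:contact} at every time.
\item If $\dim M=3$ and $\Delta$ is analytic, then $\gamma$ is $C^{1,1/2}$.
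\end{enumerate}
The exponent in \textup{(iii)} is optimal already in step four.
For the distribution on $\R^3$ spanned by $\partial_x$ and $\partial_y+(\frac13x^3-xy^3)\partial_z$, with any metric, the curve $\bigl(t^{3/2},t,-\frac4{33}t^{11/2}\bigr)$, $0\le t\le T$, is minimizing for small $T$.
\end{introtheorem}

The constant in~\eqref{eq:contact} depends on $t_0$.
We do not know whether the uniform exponent $1/3$ in Theorems~\ref{thm:A} and~\ref{thm:C}(ii) can be improved; by the examples, it cannot exceed $1/2$.

\medskip
{\bf Method.}
To prove regularity we replace a short subarc by a competitor and repair the endpoint at a fixed distance from the cut.
The error to be repaired is governed by the curvature $h$ of the distribution, which vanishes along the minimizer.
Comparison with chords gives a first H\"older exponent.
To improve it, we blow up anisotropically at a scale where the desired estimate fails.
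If the rescaled $h$ is small, the limit curve is a parabola.
Otherwise it lies on an algebraic curve, which can only be a hyperbola.
Both possibilities lead to a contradiction.

For Theorem~\ref{thm:B} we give a criterion, involving one covector and the brackets of length at most five at one point, for the existence of a singular minimizer.
The curve is obtained by contraction, and minimality reduces, after rescaling, to an inequality for functions of one variable.

\medskip
{\bf Relation to previous work.}
Cutting a curve and repairing its endpoint with commutator loops is the technique of Leonardi and Monti~\cite{LM}, developed in~\cite{HL,MPV}.
Monti~\cite{Monti} obtained $C^{1,\alpha}$ regularity in a class of rank-two Carnot groups, and Lokutsievskiy and Zelikin~\cite{LZ} proved integral H\"older estimates in general.
The result closest to Theorem~\ref{thm:A} is \cite[Theorem~1]{BCJPS}, which gives $C^1$ regularity when an abnormal lift never annihilates $\Delta^4$.
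That hypothesis is not generic: the lifts constructed for Theorem~\ref{thm:B}(i) violate it.
Theorem~\ref{thm:C} removes analyticity and the restriction on the dimension from the $C^1$ theorem of~\cite{BDFPR}; part~(iii) uses their semianalyticity theorem.
Our blowup is modelled on Simon's proof of the Schauder estimates~\cite{Simon}.
Condition~(N) of Section~\ref{sec:examples} is extracted from the example of~\cite{CLN}.
Balancing a second-order endpoint identity against the excess of length goes back to Liu and Sussmann~\cite{LS}, and is also behind~\cite{CJMRSSS,RSS,CLN}.

\medskip
{\bf Organization.}
Section~\ref{sec:cut} proves a comparison inequality and Theorem~\ref{thm:C}(i).
Section~\ref{sec:ranktwo} contains the blowup and completes the regularity statements.
Section~\ref{sec:examples} constructs the singular minimizers and is independent of the regularity proofs.

\section{Cutting a minimizer}\label{sec:cut}

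\subsection{Lifts and curvature}\label{sub:lifts}

We first fix coordinates and compute the effect of a variation on the endpoint.
We write $a\lesssim b$ for $a\le Cb$, with $C$ independent of the small parameters.

Near any point there are coordinates $(x,z)\in\R^k\times\R^d$ in which $\Delta$ is spanned by
\[
 X_i=\partial_{x_i}+A_i(x,z)\cdot\partial_z,\qquad i=1,\dots,k.
\]
A curve $(c,z)$ is horizontal if $\dot z=\sum A_i\dot c_i$.
The \emph{transport} along a path $c$ is the map sending the initial value of $z$ to its final value.
A \emph{lift} of $(c,z)$ is a curve $\lambda=(c,z,p)$, where the row vector $p$ solves $\dot p=-p\sum\partial_zA_i\,\dot c_i$.
It represents the covector $p\,(dz-\sum A_i\,dx_i)\in\Delta^\perp$.
We extend $X_i$ to the variables $(x,z,p)$ by adding $-(p\,\partial_zA_i)\cdot\partial_p$, so that $\dot\lambda=\sum\dot c_iX_i(\lambda)$.

Each bracket $Z$ of length at least two of the original fields has only $z$-components, and $X_i(p\cdot Z)=p\cdot[X_i,Z]$.
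Put
\[
 h_{ij}\coloneq p\cdot[X_i,X_j].
\]
A \emph{derivative of order $l$} of $h_{ij}$ is a function $X_{i_1}\cdots X_{i_l}h_{ij}$.
If $k=2$ we write $h=h_{12}$, and we have
\begin{equation}\label{eq:symmetry}
 X_1X_2h-X_2X_1h=p\cdot\bigl[[X_1,X_2],[X_1,X_2]\bigr]=0.
\end{equation}

Let $\gamma=(c,z):[0,T]\to\R^k\times\R^d$ be a minimizer contained in the chart, with speed bounded above and away from zero.
Let $W$ be the vector space of its lifts along which all $h_{ij}$ vanish.
In rank two, the nonzero elements of $W$ are precisely the abnormal lifts.
By the Goh condition~\cite{AS}, \cite[Chapter~12]{ABB}, a minimizer with no normal lift has an abnormal lift annihilating $\Delta^2$.
So if $W=0$, then $\gamma$ is normal and smooth.
We assume $W\ne0$, fix a basis of $W$, and consider two cases.
\begin{enumerate}[label=(\Roman*)]
\item $k=2$, and no nonzero $\lambda\in W$ has $X_1h=X_2h=0$ at all times. We set $m=1$.
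\item $d=1$. Then $W$ is a line, and we let $m\ge1$ be the least order of a derivative of some $h_{ij}$ that does not vanish identically along its generator. If the step is at most $s$, then $m+2\le s$.
\end{enumerate}
In both cases all derivatives of order less than $m$ vanish along every $\lambda\in W$.

Let $I=[t_-,t_+]\subset[0,T]$ have length $\ell$.
A \emph{variation on $I$} is a Lipschitz map $\phi:I\to\R^k$ that vanishes at $t_\pm$ and whose derivative is bounded by a fixed constant.
For $0\le\sigma\le1$, let $\Phi_\sigma$ be the transport along $c_\sigma\coloneq c|_I+\sigma\phi$.
For a lift $\lambda$ of $\gamma$, let $\lambda_\sigma=(c_\sigma,z_\sigma,p_\sigma)$ be the lift over $c_\sigma$ starting at $\lambda(t_-)$.
Define
\[
 \gamma_\phi\coloneq(c_1,z_1),\qquad
 S\coloneq\max|h_{ij}(\lambda_\sigma(t))|,
\]
where the subscript $1$ means $\sigma=1$, and the maximum is over $i,j,\sigma,t$ and the basis of $W$.
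We call $\phi$ \emph{balanced} if $k=2$, its second component is zero, and $\int_I\det(\phi,\dot c)\dd t=0$.
Set
\[
 \eps\coloneq\ell^2\norm\phi_\infty\ \text{ if $\phi$ is balanced},\qquad
 \eps\coloneq\ell\norm\phi_\infty\ \text{ otherwise}.
\]

\begin{lemma}\label{lem:variation}
We have $\norm{\Phi_\sigma-\Phi_0}_{C^1}\lesssim\eps$ near $z(t_-)$.
For each element of the basis of $W$, the error $e\coloneq(\Phi_1-\Phi_0)(z(t_-))$ satisfies
\[
 |p(t_+)\cdot e|\lesssim\ell\norm\phi_\infty S+\eps^2 .
\]
In case \textup{(II)}, $|e|\lesssim\ell\norm\phi_\infty S$.
\end{lemma}

\begin{proof}
Differentiating the horizontality equation shows that $U\coloneq\partial_\sigma z_\sigma-\sum A_i\phi_i$ solves
\[
 \dot U=\sum_j\partial_zA_j\,\dot c_{\sigma,j}\,U+\sum_{i,j}[X_i,X_j]\,\phi_i\,\dot c_{\sigma,j},\qquad U(t_-)=0.
\]
This holds for every initial value $z$.
Hence $\partial_\sigma\Phi_\sigma(z)=\int_I\sum K_{ij}(\sigma,t,z)\phi_i\dot c_{\sigma,j}\dd t$, where $K_{ij}$ is $[X_i,X_j]$ carried from time $t$ to time $t_+$ by the differential of the transport.
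The functions $K_{ij}$ and $\partial_zK_{ij}$ are bounded and Lipschitz in $t$.
For balanced $\phi$ the integrand is $K_{12}\det(\phi,\dot c)$, and we may subtract from $K_{12}$ its value at $t_-$.
Thus $\norm{\partial_\sigma\Phi_\sigma}_{C^1}\lesssim\eps$ in all cases.
Pairing with $p_\sigma$ gives
\begin{equation}\label{eq:firstvariation}
 p_\sigma(t_+)\cdot\partial_\sigma z_\sigma(t_+)=\int_I\sum_{i,j}h_{ij}(\lambda_\sigma)\,\phi_i\,\dot c_{\sigma,j}\dd t .
\end{equation}
Since $p_\sigma(t_+)=p(t_-)(D\Phi_\sigma)^{-1}=p(t_+)+O(\eps)$, integration in $\sigma$ proves the second assertion.
If $d=1$, then $p_\sigma(t_+)$ is a scalar bounded away from zero, and we divide by it before integrating.
\end{proof}

\subsection{The comparison inequality}

The next lemma bounds the length that a variation can save by the cost of restoring the endpoint.

\begin{lemma}\label{lem:comparison}
In cases \textup{(I)} and \textup{(II)}, each $t_*\in[0,T]$ has a neighborhood $J$ in $[0,T]$ such that every variation on an interval $I\subset J$ satisfies
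\begin{equation}\label{eq:comparison}
 L(\gamma|_I)-L(\gamma_\phi)\lesssim\bigl(\ell\norm\phi_\infty S\bigr)^{1/(m+2)}+\eps^{2/3}.
\end{equation}
\end{lemma}

\begin{proof}
Let $Z$ be a bracket of length $j\ge2$.
By the commutator formula for flows, there are closed polygonal loops in $\R^k$, depending continuously on a small parameter $b\in\R$, with length $O(|b|^{1/j})$ and transport $\mathrm{id}+bZ+O(|b|^{1+1/j})$ in $C^2$.

\emph{Case \textup{(I)}.}
Let $V\subset\R^d$ be the space of first variations of $z(T)$ produced by perturbing $c$ by smooth maps compactly supported in $(0,T)\setminus\{t_*\}$.
By~\eqref{eq:firstvariation}, the annihilator of $V$ is $\{p(T):\lambda\in W\}$.
Choose perturbations $\psi_i$ whose first variations are a basis of $V$.
By (I) and continuity, there are times $t_j\ne t_*$ and brackets $Z_j$ of length three such that the functionals $\lambda\mapsto p(t_j)\cdot Z_j(\gamma(t_j))$ are a basis of $W^*$.
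Take $J$ disjoint from the times $t_j$ and from the supports of the $\psi_i$.

Add $\sum a_i\psi_i$ to $c$, and insert at each $t_j$ the loop for $Z_j$ with parameter $b_j$.
The final value of $z$ changes by
\[
 \mathcal L(a,b)+O\bigl(|a|^2+|b|^{4/3}\bigr).
\]
Here $\mathcal L$ is a linear isomorphism, and the $b$-component of $\mathcal L^{-1}v$ is bounded by a constant times $\max|p(T)\cdot v|$, the maximum being over the basis of $W$.

Now also add $\phi$ on $I$.
By the $C^1$ estimate of Lemma~\ref{lem:variation}, this contributes $Pe+O(\eps(\eps+|a|+|b|))$, where $P$ is the differential of the transport along $c|_{[t_+,T]}$.
Note that $p(T)P=p(t_+)$.
The endpoint is restored if
\[
 (a,b)=-\mathcal L^{-1}\bigl(Pe+O(\eps^2+|a|^2+|b|^{4/3})\bigr),
\]
where the right side is continuous in $(a,b)$.
Put $\omega\coloneq\eps^2+\max|p(t_+)\cdot e|\lesssim\eps$.
Choose $K$ large, then $K'$ large, and then $J$ small.
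The right side maps $\{|a|\le K\eps,\ |b|\le K'\omega\}$ into itself, so Brouwer's theorem gives a solution.

The resulting curve has the endpoints of $\gamma$, and its length is at most
\[
 L(\gamma)-L(\gamma|_I)+L(\gamma_\phi)+C(\eps+\omega^{1/3}).
\]
Minimality and Lemma~\ref{lem:variation} give~\eqref{eq:comparison}.

\emph{Case \textup{(II)}.}
Choose $t_1\ne t_*$ and a bracket of length $m+2$ that is nonzero at $\gamma(t_1)$, and take $J$ away from $t_1$.
Insert the corresponding loop at $t_1$ and add $\phi$ on $I$.
The endpoint moves by $\mathcal Lb+o(b)+O(|e|+\eps|b|)$, with a constant $\mathcal L\ne0$.
For small $J$ this vanishes for some $|b|\lesssim|e|$.
The repair costs $O(|e|^{1/(m+2)})$, and Lemma~\ref{lem:variation} applies again.
\end{proof}

\subsection{H\"older continuity of the velocity}

We apply the comparison inequality to chords.
The curvature turns out to be one order smaller on the convex hull of a subarc than Taylor's formula at a single point predicts.

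\begin{lemma}\label{lem:holder}
In cases \textup{(I)} and \textup{(II)}, $\gamma$ is $C^{1,1/(2m+4)}$ in arclength.
\end{lemma}

\begin{proof}
Parametrize by arclength, and let $I\subset J$.
Let $v$ be the mean of $\dot c$ on $I$, and define $\phi$ by $\dot\phi=v-\dot c$.
Each $c_\sigma$ lies in the convex hull of $c(I)$.

Let $\lambda$ belong to the basis of $W$, and let $G$ be a derivative of order $m-1$ of some $h_{ij}$.
There is a linear form $\Gamma$, with coefficients $X_iG(\lambda(t_-))$, such that
\[
 G(\lambda_\sigma(t))=\Gamma\bigl(c_\sigma(t)-c(t_-)\bigr)+O(\ell^2).
\]
For $\sigma=0$ the left side is zero.
So $\Gamma(\,\cdot-c(t_-))=O(\ell^2)$ on $c(I)$, and hence on its convex hull.
Therefore $G(\lambda_\sigma)=O(\ell^2)$ for all $\sigma$.
The derivatives of lower order vanish at $\lambda(t_-)$, so integrating $m-1$ times gives $S\lesssim\ell^{m+1}$.

Measure vectors with the metric frozen at $\gamma(t_-)$.
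Then $|\dot c|=1+O(\ell)$ and $L(\gamma_\phi)=\ell|v|+O(\ell^2)$.
Since $1-|v|^2\le2(1-|v|)$, inequality~\eqref{eq:comparison} with $\eps\lesssim\ell^2$ yields
\[
 \int_I|\dot c-v|^2\dd t\le2\bigl(L(\gamma|_I)-L(\gamma_\phi)\bigr)+O(\ell^2)\lesssim\ell^{1+1/(m+2)}.
\]
The lemma follows from Campanato's characterization of H\"older functions.
\end{proof}

Regularity is local and $m+2\le s$, so this proves Theorem~\ref{thm:C}(i).

\section{Regularity in rank two}\label{sec:ranktwo}

\begin{theorem}\label{thm:ranktwo}
Let $\gamma$ be a minimizer of a rank-two structure.
Assume that $\dim M=3$, or that no nonconstant subarc of $\gamma$ has an abnormal lift contained in $(\Delta^3)^\perp$.
Then $\gamma$ is $C^{1,1/3}$ and satisfies~\eqref{eq:contact} at every time.
\end{theorem}

By Lemma~\ref{lem:holder}, $\gamma$ is $C^{1,\alpha_0}$ for some $0<\alpha_0<1/3$.
Near a given point of $\gamma$, straighten a horizontal vector field that is independent of $\dot\gamma$.
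This gives coordinates $(x,y,z)\in\R\times\R\times\R^d$ and a frame
\begin{equation}\label{eq:frame}
 X=\partial_x,\qquad Y=\partial_y+A(x,y,z)\cdot\partial_z,\qquad\text{so that}\quad h=p\,A_x.
\end{equation}
After shortening $\gamma$, we can write $\gamma(y)=(f(y),y,z(y))$ with $f\in C^{1,\alpha_0}$.
We define $W$ and $m$ for this arc, and we may assume $W\neq0$.
Either (I) holds, or (II) holds with $m\ge2$.
Let $J$ be a compact interval as in Lemma~\ref{lem:comparison}.

All variations in this section replace $f$ by $f+\phi$ with $\int\phi\dd y=0$, so they are balanced.
We say that we \emph{center at $y_0$} when we translate and shear the $(x,y)$-plane so that $y_0=0$ and $f(0)=f'(0)=0$.
This preserves $X$, $h$ and the form~\eqref{eq:frame}, with bounds uniform in $y_0$.
After centering, let $\Lambda(u)$ be the norm of $uX+Y$ at $\gamma(0)$; then $\Lambda''>0$.
If $I$ lies within distance $O(\ell)$ of $0$, freezing the metric gives
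\begin{equation}\label{eq:frozen}
 L(\gamma|_I)-L(\gamma_\phi)=\int_I\bigl[\Lambda(f')-\Lambda(f'+\phi')\bigr]\dd y+O\bigl(\ell\norm{\phi'}_{L^1}\bigr).
\end{equation}

\subsection{The uniform exponent}

We now remove the dependence of the exponent on $m$.

\begin{lemma}\label{lem:uniform}
Let $\alpha=1/3$ if $m=1$, and $\alpha=1/2$ if $m\ge2$. Then $f\in C^{1,\alpha}(J)$.
\end{lemma}

\begin{proof}
\emph{Step 1: the blowup.}
Suppose not.
Then the finite numbers
\[
 K_j\coloneq\sup_{y\ne y'\in J}\frac{|f'(y)-f'(y')|}{|y-y'|^\alpha+j^{-1}|y-y'|^{\alpha_0}}
\]
tend to infinity.
Choose points $y_j<y_j+\ell$ at which the quotient is at least $K_j/2$, and put $\theta\coloneq|f'(y_j+\ell)-f'(y_j)|$.
We omit the index $j$ from $\ell$ and $\theta$.
As $j\to\infty$,
\begin{equation}\label{eq:scales}
 \ell\to0,\qquad\theta\to0,\qquad\ell^\alpha/\theta\to0.
\end{equation}
Center at $y_j$ and set $F_j(\tau)\coloneq f(\ell\tau)/(\theta\ell)$.
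Then $F_j(0)=F_j'(0)=0$, $|F_j'(1)|=1$, and
\[
 |F_j'(\tau)-F_j'(\tau')|\le2\max\{|\tau-\tau'|^\alpha,|\tau-\tau'|^{\alpha_0}\}.
\]
Along a subsequence, the domains converge to an interval $\mathcal D$, which is $\R$ or a closed half-line, and $F_j\to F$ locally in $C^1$.
The function $F'$ is nonconstant and grows sublinearly.
Hence \emph{$F$ is not a polynomial}.

\emph{Step 2: polynomial approximation of $h$.}
Put $\kappa\coloneq\theta^{2m+3}\ell^m$.
Let $\psi$ be smooth and compactly supported in the interior of $\mathcal D$, with $\int\psi=0$.
Consider the variation $\phi(y)=\theta\ell\,\psi(y/\ell)$, and fix $\lambda$ in the basis of $W$.
We claim that there are polynomials $Q_j(\xi,\tau)$ of bounded degree, independent of $\psi$, such that:
\begin{enumerate}[label=(\alph*)]
\item the coefficient of $\xi^a\tau^b$ is $O(\theta^a\ell^{a+b})$;
\item for $0\le i\le m$, uniformly for bounded $\tau$ and $0\le\sigma\le1$,
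\[
 (\theta\ell)^i\,X^ih\bigl(\lambda_\sigma(\ell\tau)\bigr)=\partial_\xi^iQ_j\bigl(F_j(\tau)+\sigma\psi(\tau),\tau\bigr)+o\bigl(\norm{Q_j}+\kappa\bigr).
\]
\end{enumerate}
Here $\norm{Q_j}$ is the largest absolute value of a coefficient.
For $\sigma=0$ we read $\lambda_\sigma=\lambda$, and (b) holds on bounded subsets of the whole domain of $F_j$.

If $m=1$, let
\begin{equation}\label{eq:quadratic}
 \Pi(x,y)\coloneq x\,Xh+y\,Yh+\tfrac12x^2XXh+xy\,XYh+\tfrac12y^2YYh,
\end{equation}
with coefficients evaluated at $\lambda(0)$.
Consider any path of length $O(\ell)$ that starts at $\lambda(0)$ and is tangent to the span of $X$ and $Y$.
By~\eqref{eq:symmetry}, along it we have $Xh=\Pi_x+O(\ell^2)$ and $Yh=\Pi_y+O(\ell^2)$, and hence $h=\Pi+O(\ell^3)$.
By~\eqref{eq:scales}, $\ell^3=o(\theta^5\ell)=o(\kappa)$.
So $Q_j(\xi,\tau)\coloneq\Pi(\theta\ell\xi,\ell\tau)$ has the required properties.

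If $m\ge2$, then $z$ and $p$ are scalars.
Let $\hat z$ solve $\hat z'=A(0,y,\hat z)$ with $\hat z(0)=z(0)$.
Let $\Pi$ be the Taylor polynomial of degree $2m+1$ of the smooth function $p(0)A_x(x,y,\hat z(y))$, and define $Q_j$ from $\Pi$ as before.
On a box $|x|\lesssim\theta\ell$, $|y|\lesssim\ell$, that function is $O(\norm{Q_j}+\ell^{2m+2})$.
Along a graph in the box,
\[
 |(z-\hat z)'|\le|A(x,y,\hat z)-A(0,y,\hat z)|+C|z-\hat z|.
\]
Gronwall's inequality, applied along $\lambda$ and then along $\lambda_\sigma$, gives $|z_\sigma-\hat z|\lesssim\ell^2(\norm{Q_j}+\ell^{2m+2})$.
Now (b) follows from $X^ih=p\,\partial_x^{i+1}A$, from $p_\sigma=p(0)(1+O(\ell))$, and from $\ell^{2m+2}=o(\kappa)$.

\emph{Step 3: $\norm{Q_j}=o(\kappa)$.}
Otherwise, along a subsequence, $\norm{Q_j}\gtrsim\kappa$ and $Q_j/\norm{Q_j}\to Q\ne0$.
By~\eqref{eq:scales}, $\ell^m=o(\theta^3)$ and $\ell^{m+1}=o(\theta^{m+3})$.
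So (a) implies that
\begin{equation}\label{eq:absent}
 Q\text{ has no monomial }\xi^a\tau^b\text{ with }a\ge2m,\text{ or with }a\ge m\text{ and }a+b>2m.
\end{equation}
By (b) with $\sigma=0$, the polynomials $\partial_\xi^iQ$, $i<m$, vanish on the graph of $F$.

Let $P$ be an irreducible factor of $Q$ that vanishes at infinitely many points of this graph.
Then $P$ involves $\xi$, and by B\'ezout's theorem it divides $\partial_\xi^iQ$ for all $i<m$.
Thus $P^m$ divides $Q$.
Since $Q$ has degree less than $2m$ in $\xi$, there is exactly one such factor, and it has the form $P=B(\tau)\xi-B_0(\tau)$ with $B,B_0$ coprime.
By continuity, $BF=B_0$ on all of $\mathcal D$.
Hence $B$ has no zero in $\mathcal D$.
Also $\deg B\ge1$, because $F$ is not a polynomial.

Order monomials first by their degree in $\xi$ and then by their degree in $\tau$.
The leading monomial of $Q$ is $\xi^m\tau^{m\deg B}$ times that of $Q/P^m$.
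By~\eqref{eq:absent}, $\deg B=1$ and $Q/P^m$ is constant.
In particular $B$ has a real zero, so $\mathcal D$ is a half-line.
Its endpoint corresponds to an endpoint $\bar y$ of $J$, and $y_j\to\bar y$.

The polynomial $\partial_\xi^mQ$ is a nonzero multiple of $B^m$, so it does not vanish over the endpoint of $\mathcal D$.
By (b), $X^mh(\lambda(\bar y))\ne0$.
Near $\lambda(\bar y)$, the equation $X^{m-1}h=0$ therefore determines $x$ as a smooth function of $(y,z,p)$.
Then $(z,p)$ solves a smooth differential equation, and $f$ is smooth near $\bar y$.
This gives $\theta\lesssim\ell$, contrary to~\eqref{eq:scales}.

\emph{Step 4: conclusion.}
By Step~3 and (b), $S=o(\kappa)$.
Lemma~\ref{lem:comparison} gives
\[
 L(\gamma|_I)-L(\gamma_\phi)\le o\bigl((\theta\ell^2\kappa)^{1/(m+2)}\bigr)+O\bigl((\theta\ell^3)^{2/3}\bigr)=o(\theta^2\ell).
\]
By~\eqref{eq:frozen}, and because $\ell=o(\theta)$, the left side equals
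\[
 -\tfrac12\Lambda''(0)\,\theta^2\ell\Bigl(\int(2F'\psi'+\psi'^2)\dd\tau+o(1)\Bigr).
\]
So the integral is nonnegative.
Replacing $\psi$ by its small multiples, we get $\int F'\psi'=0$ for every test function $\psi$ of mean zero.
Thus $F''$ is constant, contradicting Step~1.
\end{proof}

\subsection{The pointwise exponent}

At a fixed point there is a simpler alternative: either the quadratic part of $h$ constrains the curve, or cutting is especially cheap.

\begin{lemma}\label{lem:pointwise}
After centering at the given point, $f(y)=O(|y|^{3/2})$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:uniform}, we may assume $m=1$, and we know that $f'(y)=O(|y|^{1/3})$.
By symmetry we consider only $y>0$.

Suppose first that the polynomial $\Pi$ in~\eqref{eq:quadratic} is nonzero for some $\lambda\in W$.
We have $\Pi(f(y),y)=O(y^3)$ and $f(y)=o(y)$, so the coefficient of $y$ is zero.
If the coefficient of $x$ is nonzero, then $f=O(y^2)$.
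Otherwise the coefficient of $y^2$ is zero too, and $f\cdot(ay+bf)=O(y^3)$ with $(a,b)\ne0$.
This gives $f=O(y^2)$ if $a\ne0$, and $f=O(y^{3/2})$ if $a=0$.

Suppose now that $\Pi=0$ for every $\lambda\in W$.
On $I=[0,\ell]$, let $q_\ell(y)=a_\ell+b_\ell y$ be the $L^2$ projection of $f'$ onto affine functions.
Define $\phi(y)\coloneq\int_0^y(q_\ell-f')$, and define $\theta\ge0$ by $\theta^2\ell=\int_I\phi'^2$.
Since $\phi'$ is orthogonal to $1$ and $y$, the function $\phi$ is a balanced variation.
Moreover, $\norm\phi_\infty\le\norm{\phi'}_{L^1}\le\theta\ell$.

The derivatives of $h$ of order at most two vanish at $\lambda(0)$.
Hence $h(\lambda_\sigma(y))$ is a sum of triple iterated integrals of third derivatives of $h$ against the components of $c_\sigma'$.
For $\sigma=0$ the sum is zero.
Changing $\sigma$ changes $c_\sigma'$ by $O(\theta\ell)$ in $L^1$, and $\lambda_\sigma$ by $O(\theta\ell)$ uniformly.
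So $S\lesssim\theta\ell^3$.

By convexity, $\Lambda(f')-\Lambda(q_\ell)\ge-\Lambda'(q_\ell)\phi'+c_0\phi'^2$ for a constant $c_0>0$.
As $q_\ell=O(\ell^{1/3})$ on $I$, the function $\Lambda'(q_\ell)$ is affine up to $O(\ell^{2/3})$.
Now~\eqref{eq:frozen} and~\eqref{eq:comparison} give
\[
 \theta^2\ell\lesssim\theta\ell^{5/3}+(\theta^2\ell^5)^{1/3}+(\theta\ell^3)^{2/3},
 \qquad\text{and so}\qquad\theta\lesssim\ell^{1/2}.
\]
Comparing the scales $\ell$ and $\ell/2$, we obtain $|a_\ell-a_{\ell/2}|+\ell\,|b_\ell-b_{\ell/2}|\lesssim\ell^{1/2}$.
Since $a_\ell\to0$, summing over smaller scales gives $|a_\ell|\lesssim\ell^{1/2}$.
Summing over larger scales gives $|b_\ell|\lesssim\ell^{-1/2}$.
Therefore $f(\ell)=\int_0^\ell q_\ell=O(\ell^{3/2})$.
\end{proof}

\subsection{Proof of the regularity theorems}

\begin{proof}[Proof of Theorem~\ref{thm:ranktwo}]
By Lemma~\ref{lem:uniform}, $f$ is $C^{1,1/3}$, and $z$ is $C^2$ because $z'=A(f,y,z)$.
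So arclength is a $C^{1,1/3}$ function of $y$ with positive derivative.
After centering, it equals
\[
 \Lambda(0)y+\Lambda'(0)f(y)+O(|y|^{5/3})=\Lambda(0)y+O(|y|^{3/2})
\]
by Lemma~\ref{lem:pointwise}.
Both conclusions thus pass to the arclength parametrization.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
By~\cite{CJT}, there is an open dense set of rank-$k$ distributions for which every nonconstant abnormal curve has corank one and minimal order.
We intersect it with the open dense set of bracket-generating distributions.
For $k\ge3$, these two properties exclude abnormal lifts contained in $(\Delta^2)^\perp$, so all minimizers are smooth.
For $k=2$, they say that the abnormal lift of a unit-speed abnormal curve is unique up to a scalar and lies outside $(\Delta^3)^\perp$ at almost every time.
This holds for each abnormal subarc of a minimizer, so Theorem~\ref{thm:ranktwo} applies.
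\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}\textup{(ii)} and \textup{(iii)}]
Part (ii) is contained in Theorem~\ref{thm:ranktwo}.
For (iii), we may assume that $\gamma$ is abnormal and choose the coordinates~\eqref{eq:frame} analytic.
By \cite[Theorem~1.1]{BDFPR}, the image of an abnormal curve of an analytic bracket-generating distribution in dimension three is a semianalytic curve.
So, after centering at any point, $f$ has a convergent Puiseux expansion on each side.
By Lemma~\ref{lem:pointwise}, all its exponents are at least $3/2$.
Hence $f'$ is $\frac12$-H\"older near that point.
\end{proof}

\section{Stable $C^{1,1/2}$ minimizers}\label{sec:examples}

We work with a frame of the form~\eqref{eq:frame}, extended to the variable $p$ as in~\S\ref{sub:lifts}.
The frame need not be orthonormal.
Let $\lambda_0=(0,0,0,p_0)$ be a point at which
\begin{equation}\label{eq:common}
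 h=Xh=Yh=XYh=YYh=0 .
\end{equation}
We consider two further conditions at $\lambda_0$:
\begin{align}
 &XXh=2,\qquad YYYh=-6;\tag{C}\\
 &XXh=YYYh=0,\qquad YYXh=2,\qquad XYYh=-\tfrac{27}4.\tag{N}
\end{align}
The model for (C) is the cusp $h=x^2-y^3$.
The example of~\cite{CLN} satisfies (N) after scaling the covector.

\begin{theorem}\label{thm:criterion}
Assume~\eqref{eq:common} and one of \textup{(C)}, \textup{(N)}.
Assume also that $A_x(0)\ne0$ or $A_z\equiv0$.
Then there is a $C^{1,1/2}$ horizontal curve $\gamma(y)=(f(y),y,\bar z(y))$ with $\gamma(0)=0$ and
\[
 f'(y)=\tfrac32|y|^{1/2}+O(|y|),
\]
defined for small $y\ge0$ in case \textup{(C)} and for small $|y|$ in case \textup{(N)}, with the following property.
For every metric and all small $T$, its restriction $\gamma_T$ to $|y|\le T$ is the unique minimizer between its endpoints.
\end{theorem}

In arclength, the $x$-coordinate of $\gamma$ has absolute value comparable to $|t|^{3/2}$.
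So $\gamma_T$ is exactly $C^{1,1/2}$ at the origin.

\subsection{The candidate curve}

We construct $\gamma$ together with a lift on which $h$ vanishes.
Put $(\nu,r_0)=(3/2,2)$ in case (C), and $(\nu,r_0)=(2,1)$ in case (N).

\begin{lemma}\label{lem:candidate}
There is a horizontal curve $\gamma$ with $f'=\frac32|y|^{1/2}+O(|y|)$, smooth for $y\ne0$, whose lift $\lambda$ through $\lambda_0$ satisfies
\[
 h(\lambda(y))=0,\qquad Xh(\lambda(y))=r_0|y|^\nu+O(|y|^{\nu+1/2}),\qquad|f''(y)|=\tfrac34|y|^{-1/2}+O(1).
\]
\end{lemma}

\begin{proof}
We look for $u=f'$ in the form $u_0+v$, where $u_0=\frac32|y|^{1/2}$ and $v$ is continuous with $\norm v\coloneq\sup|v(y)/y|\le K$.
We work on $|y|\le T_0$, with $y\ge0$ in case (C), and take $KT_0^{1/2}$ small.
Each $v$ determines a lift $\lambda$ through $\lambda_0$.
It suffices to solve $u=-Yh/Xh$ along $\lambda$, since then $(h\circ\lambda)'=uXh+Yh=0$.

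Write $\cO(|y|^a)$ for a quantity that is bounded by $C|y|^a$ and changes by at most $C|y|^{a+1/2}\norm{v-\tilde v}$ when $v$ is replaced by $\tilde v$, with $C$ independent of $K$.
We have $u=\cO(|y|^{1/2})$, and $G\circ\lambda=\cO(1)$ for smooth $G$.
We expand by iterating
\[
 G(\lambda(y))=G(\lambda_0)+\int_0^y(uXG+YG)\dd s .
\]

In case (C), we get $XXh=2+\cO(y)$, $XYh=\cO(y)$ and $YYh=-6y+\cO(y^{3/2})$.
Using~\eqref{eq:symmetry},
\[
 Xh=2f+\cO(y^2),\qquad Yh=-3y^2+\cO(y^{5/2}),\qquad
 -\frac{Yh}{Xh}=\frac{3y^2}{2f}+\cO(y).
\]
The main term equals $u_0$ when $v=0$.
Since $|f-\tilde f|\le\frac12y^2\norm{v-\tilde v}$, its Lipschitz constant is at most $\frac34+O(KT_0^{1/2})$.

In case (N), we get $XXh=\cO(|y|)$, $XYh=2y+\cO(|y|^{3/2})$ and $YYh=-\frac{27}4f+\cO(y^2)$.
Hence $Xh=y^2+\cO(|y|^{5/2})$ and $Yh=\int_0^y(2su-\frac{27}4f)\dd s+\cO(|y|^3)$, so that
\[
 -\frac{Yh}{Xh}=\int_0^1\frac{27-35\sigma}4\,u(\sigma y)\dd\sigma+\cO(|y|).
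\]
The integral operator fixes $u_0$.
Its norm on the functions $v$ is at most
\[
 \int_0^1\frac{|27-35\sigma|}4\,\sigma\dd\sigma\le\frac{11}{24}+\frac{16}{35}<0.92 .
\]

In both cases the map $v\mapsto-Yh/Xh-u_0$ sends $0$ to a function of norm at most $C$.
For $K=20C$ and $T_0$ small, it has Lipschitz constant at most $0.95$ on the ball of radius $K$.
So it has a fixed point.
For $y\neq0$, the lift solves a smooth differential equation.
The estimate for $f''$ follows from the expansions above and the identity $f''Xh+u^2XXh+2uXYh+YYh=0$.
\end{proof}

In case (C), we extend $\gamma$ and its lift to $y<0$ by taking $f=0$.
By~\eqref{eq:common}, $h(\lambda(y))=O(|y|^3)$ and $Xh(\lambda(y))=O(y^2)$ there.

\subsection{Proof of minimality}

We derive one inequality from the length of a competitor and one from its endpoint, and show that they are incompatible.

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
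Fix a metric, and suppose that the conclusion fails along a sequence $T\to0$.
Then there are horizontal curves $\eta=(x,y,z)$ with the endpoints of $\gamma_T$ and with $L(\eta)\le L(\gamma_T)$ that are not reparametrizations of $\gamma_T$.
They stay within $O(T)$ of the origin.
The symbol $o(\cdot)$ refers to this sequence.
Along $\eta$, put
\[
 \xi\coloneq x-f(y),\qquad\zeta\coloneq z-\bar z(y).
\]
Both vanish at the two endpoints.

\emph{Step 1: the length.}
Let $|\cdot|_y$ be the norm on $\R^2$ given by the metric at $\gamma(y)$.
Put $\tau(y)\coloneq(f'(y),1)$ and $v\coloneq(\dot x,\dot y)$, and parametrize $\eta$ by $s$ so that $|v|_y=|\tau(y)|_y$.
The parameter interval has length $O(T)$.
We choose its origin so that $y(0)=0$; in case (C), we take $s=0$ at the initial point.

Let $\beta(y)$ be the derivative of $u\mapsto|(u,1)|_y$ at $u=f'(y)$, and let $\mu>0$ be the second derivative for $u=y=0$.
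Since $v-\tau=(\dot\xi,0)+(\dot y-1)\tau$ and $|v|_y=|\tau|_y$,
\begin{equation}\label{eq:speed}
 |v|_y=\frac{|v-\tau|_y^2}{2|\tau|_y}+\beta(y)\dot\xi+|\tau|_y\,\dot y .
\end{equation}
Define $\delta$ by $\mu\delta^2=\int|v-\tau|_y^2/|\tau|_y\dd s$.
Then $\delta>0$, because $\eta\ne\gamma_T$, and $\delta\to0$.
The component of $v-\tau$ orthogonal to $\tau$ gives the first of the bounds
\begin{equation}\label{eq:energy}
 \int\dot\xi^2\le(1+o(1))\delta^2,\qquad\int(\dot y-1)^2\lesssim\delta^2,\qquad|y-s|\lesssim\delta|s|^{1/2}.
\end{equation}
The second holds because $(1,0)$ and $\tau$ are uniformly independent, and the third follows from it.
With $\rho\coloneq|s|+\delta$, we deduce that $|\xi|+|y-s|\lesssim\delta\sqrt T=o(\rho)$.
Also $|\dot\zeta|\lesssim|\xi|+|\zeta|$, so $\max|\zeta|\lesssim\int|\xi|$.

The last term of~\eqref{eq:speed} integrates to $L(\gamma_T)$.
The speed of $\eta$ differs from $|v|_y$ by $O(|\xi|+|\zeta|)$.
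Thus $L(\eta)\le L(\gamma_T)$ implies
\[
 \frac\mu2\delta^2\le-\int\beta(y)\dot\xi\dd s+C\int|\xi|\dd s .
\]
By Lemma~\ref{lem:candidate}, $|\beta'(y)|\le\frac34\mu|y|^{-1/2}+C$.
Hence $|\beta(y)-\beta(s)|\lesssim|y-s|\,|s|^{-1/2}\lesssim\delta$, and replacing $\beta(y)$ by $\beta(s)$ changes the integral by $O(\delta^2\sqrt T)$.
Integrating by parts, we obtain
\begin{equation}\label{eq:gain}
 \int|s|^{-1/2}|\xi|\dd s\ge\bigl(\tfrac23-o(1)\bigr)\delta^2 .
\end{equation}

\emph{Step 2: the endpoint.}
Choose symmetric bilinear forms $G(y)$ on $\R^d$, of class $C^1$ in $y$, such that $G(A_x,\cdot)=h_z$ along $\lambda$.
This is possible if $A_x(0)\ne0$; if $A_z\equiv0$, take $G=0$.
Let $p(y)$ be the covector of $\lambda$.
We have
\[
 p'=-pA_z,\qquad\dot\zeta=\bigl[A(f+\xi,y,\bar z+\zeta)-A(f,y,\bar z)\bigr]\dot y .
\]
So the $s$-derivative of $p\cdot\zeta-\frac12G(\zeta,\zeta)$ has the form $R\,\dot y$, and
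\begin{equation}\label{eq:endpoint}
 \int R\,\dot y\dd s=0 .
\end{equation}
In the Taylor expansion of $R$, the choice of $G$ cancels the term $\xi\,h_z\zeta$.
With coefficients evaluated at $\lambda(y)$,
\[
 R=h\xi+\tfrac12Xh\,\xi^2+\tfrac16XXh\,\xi^3+\tfrac12\mathcal B_y(\zeta)+O\bigl(\xi^4+\xi^2|\zeta|+|\xi||\zeta|^2+|\zeta|^3\bigr),
\]
where $\mathcal B_y(\zeta)\coloneq pA_{zz}(\zeta,\zeta)-G'(\zeta,\zeta)-2G(A_z\zeta,\zeta)$.
Put
\[
 D\coloneq\rho^\nu\xi^2+|\zeta|^2,\qquad N\coloneq\int\rho^\nu\xi^2\dd s .
\]
Since $\xi$ and $y-s$ are $o(\rho)$, and $\nu\le2$, Lemma~\ref{lem:candidate} gives
\begin{equation}\label{eq:R}
 R=h\xi+\frac{r_0}2|s|^\nu\xi^2+\frac16XXh(\lambda_0)\,\xi^3+\frac12\mathcal B_0(\zeta)+o(D).
\end{equation}

The term $h\xi$ occurs only in case (C), at times when $y<0$.
At such times~\eqref{eq:energy} gives $s,|y|,|\xi|\lesssim\delta^2$, so $\int|h\xi|\lesssim\delta^{10}$.
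The cubic term also occurs only in case (C).
There $\xi(0)=0$, so $|\xi|\lesssim\delta s^{1/2}\le\rho^{3/2}$.
Consequently $R-h\xi=O(D)$ in both cases.

\emph{Step 3: the terms containing $\zeta$.}
A function $g$ that vanishes at both endpoints satisfies $\int g^2=-2\int sg\dot g$, and hence Hardy's inequality $\int g^2\le4\int s^2\dot g^2$.
Applying it to $\zeta$ and absorbing $\int s^2|\zeta|^2$, we get
\[
 \int|\zeta|^2\lesssim\int s^2\xi^2\lesssim T^{2-\nu}N .
\]
In particular $\int D\lesssim N$.
We claim that
\begin{equation}\label{eq:B}
 \int\mathcal B_0(\zeta)\dd s\ge-o(N).
\end{equation}
In case (C) this is immediate, as $\nu<2$.

In case (N), let $b\coloneq A_x(0)$.
Differentiate $G(A_x,\cdot)=h_z$ at $y=0$, where $\lambda'=Y$.
This yields
\[
 \mathcal B_0(b)=pA_{zz}(b,b)-Y(h_z)\,b+h_z\,Y(A_x)-2h_zA_zb .
\]
The extended fields satisfy $[X,Y]=A_x\cdot\partial_z-h_z\cdot\partial_p$, and at $\lambda_0$
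\[
 \partial_z(Yh)\,b=Y(h_z)\,b+h_zA_zb-pA_{zz}(b,b),\qquad\partial_p(Yh)=Y(A_x)-A_zb .
\]
Together with~\eqref{eq:symmetry}, these identities show that
\[
 \mathcal B_0(b)=-[X,Y]Yh=YYXh-XYYh=\tfrac{35}4>0 .
\]
Let $\pi$ be a projection of $\R^d$ with kernel $\R b$.
Then $\mathcal B_0(\zeta)\ge-C|\pi\zeta|^2$.
Moreover $|\pi\dot\zeta|\le o(|\xi|)+C|\zeta|$, so Hardy's inequality gives $\int|\pi\zeta|^2=o(N)$.
This proves~\eqref{eq:B}.

\emph{Step 4: removing the factor $\dot y$.}
Since $\rho\ge\delta$, we have $|\dot D|\lesssim D/\delta+\rho^\nu|\xi\dot\xi|$.
Hence $\max D\le CN/\delta+o(\delta N^{1/2})$.
By the Cauchy--Schwarz inequality and~\eqref{eq:energy},
\[
 \int D\,|\dot y-1|\dd s\lesssim\delta\,(N\max D)^{1/2}\le C\delta^{1/2}N+o\bigl(\delta^{3/2}N^{3/4}\bigr)=o(N+\delta^6).
\]
Combining this with~\eqref{eq:endpoint}, \eqref{eq:R} and~\eqref{eq:B}, we arrive at
\begin{equation}\label{eq:loss}
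 \frac{r_0}2\int|s|^\nu\xi^2\dd s+\frac16XXh(\lambda_0)\int\xi^3\dd s\le o(N+\delta^6).
\end{equation}

\emph{Step 5: rescaling.}
Let $\Xi(\sigma)\coloneq\delta^{-3/2}\xi(\delta\sigma)$, extended by zero, and put $\mathcal N\coloneq\int|\sigma|^\nu\Xi^2\dd\sigma$.
By~\eqref{eq:energy} and~\eqref{eq:gain},
\begin{equation}\label{eq:rescaled}
 \int\Xi'^2\le1+o(1),\qquad\int|\sigma|^{-1/2}|\Xi|\ge\tfrac23-o(1).
\end{equation}
The first bound and the Poincar\'e inequality on $[-2,2]$ give $\int_{-1}^1\Xi^2\lesssim1+\mathcal N$.
Therefore $N+\delta^6\lesssim\delta^{\nu+4}(1+\mathcal N)$.

In case (N), inequality~\eqref{eq:loss} becomes $\mathcal N\le o(1+\mathcal N)$, so $\mathcal N\to0$.
By equicontinuity, $\Xi\to0$ uniformly on $[-1,1]$.
By Cauchy--Schwarz, $\int_{|\sigma|>1}|\sigma|^{-1/2}|\Xi|\le\mathcal N^{1/2}\to0$.
This contradicts~\eqref{eq:rescaled}.

In case (C), inequality~\eqref{eq:loss} gives $3\mathcal N\le\int|\Xi|^3+o(1+\mathcal N)$.
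Since $\Xi(0)=0$, we have $|\Xi(\sigma)|\le(1+o(1))\sqrt\sigma$.
Hence
\begin{align*}
 (1-o(1))\,\mathcal N&\le\int\Xi^2\bigl(|\Xi|-2\sigma^{3/2}\bigr)_+\dd\sigma+o(1)\\
 &\le\int_0^{1/2}\bigl(\sigma^{3/2}-2\sigma^{5/2}\bigr)\dd\sigma+o(1)=\frac{\sqrt2}{70}+o(1).
\end{align*}
As $\sqrt2/70<1/48$, eventually $\mathcal N\le1/48$.
Splitting the integral at $\sigma=1/4$, we find
\[
 \int\sigma^{-1/2}|\Xi|\dd\sigma\le\frac14+o(1)+\Bigl(\frac1{48}\int_{1/4}^\infty\sigma^{-5/2}\dd\sigma\Bigr)^{1/2}=\frac7{12}+o(1).
\]
Since $7/12<2/3$, this contradicts~\eqref{eq:rescaled} too.
\end{proof}

For $A=\frac13x^3-xy^3$ on $\R^3$ and $p=1$, we have $h=x^2-y^3$.
Condition (C) holds, and $h=0$ forces $f=y^{3/2}$.
This proves the last assertion of Theorem~\ref{thm:C}.

\subsection{Open sets of distributions}

It remains to find covectors satisfying the criterion.

\begin{proof}[Proof of Theorem~\ref{thm:B}]
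(i) Take coordinates~\eqref{eq:frame} with origin at $q$.
The free Lie algebra on two generators has dimension $14$ in degrees at most five.
So, by hypothesis, evaluation at $q$ is injective in these degrees.
The nine functions in~\eqref{eq:common} and (N) are the pairings of $p$ with nine nonzero Lie monomials.
These have distinct bidegrees, except for
\[
 [Y,[Y,[X,[X,Y]]]]\qquad\text{and}\qquad[X,[Y,[Y,[X,Y]]]].
\]
These two do not belong to the second derived algebra, and their difference $\pm[[X,Y],[Y,[X,Y]]]$ is a nonzero element of it.
Thus the nine monomials are linearly independent, and we can choose $p_0$ so that~\eqref{eq:common} and (N) hold.
As $A_x(0)=[X,Y](q)\ne0$, Theorem~\ref{thm:criterion} applies.

The existence of a point $q$ with $\dim\Delta_q^5=14$ is an open condition on $\Delta$.
If $\dim M\ge14$ it is dense, because at a given point it fails only on a proper algebraic set of jets.

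(ii) On $\R^n$, $n=\dim M$, consider the frame~\eqref{eq:frame} with
\[
 A=\bigl(x,\ \tfrac13x^3-xy^3+\tfrac12z_1^2,\ 0,\dots,0\bigr).
\]
For $p_2=1$ we compute
\begin{gather*}
 h=p_1+x^2-y^3,\qquad Xh=2x,\qquad Yh=-3y^2-z_1,\\
 XXh=2,\qquad XYh=0,\qquad YYh=-6y-x,\qquad YYYh=-6.
\end{gather*}
Fix $p_2=1$, and set the remaining components of $p$ and $z$, other than $p_1$ and $z_1$, equal to zero.
The map
\[
 (x,y,z_1,p_1)\longmapsto\bigl(h,\ Xh,\ Yh,\ XXh\cdot YYh-(XYh)^2\bigr)
\]
vanishes at the origin, and its differential there is invertible.

Consider a distribution close to this model near the origin.
After straightening its first generator, it has a frame~\eqref{eq:frame} with $A$ close to the model.
By the inverse function theorem, the four functions above have a common zero $\lambda_0$ near the original one.
At $\lambda_0$ we have $XXh>0$, $YYYh<0$ and $A_x\neq0$, and the number $c\coloneq XYh/XXh$ is small.
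Translate $\lambda_0$ over the origin, and replace $Y$ by $Y-cX$ by a shear.
Then~\eqref{eq:common} holds, and the two signs are unchanged.
Rescaling $x$ and $p$ gives (C), so Theorem~\ref{thm:criterion} applies for every metric.

Finally, given a plane field on $M$, choose a chart in which it agrees with the model at the origin.
Interpolating the coefficients, we obtain a plane field equal to the model near the origin.
The bracket-generating distributions in a small neighborhood of it form the required open set.
\end{proof}

\end{document}
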